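\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\parskip\medskipamount
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\sC}{\mathcal C}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\dif}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}

\title{\bf Instability of the Liouville property\\ on groups of subexponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

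\begin{document}
\maketitle

\begin{abstract}
By a theorem of Avez, bounded harmonic functions on a Cayley graph of subexponential growth are constant. We show that this theorem does not survive small perturbations of the edge weights: the standard Cayley graph of the first Grigorchuk group carries conductances that tend to $1$ at a polynomial rate and admit a nonconstant bounded harmonic function. Conversely, on every graph of bounded degree, a perturbation preserves the Liouville property if $\int_0^\infty\delta\log(1+N(\delta))\dif\delta<\infty$, where $N(\delta)$ counts the edges changed by more than $\delta$. This condition is sharp up to logarithmic factors, already for a group of intermediate growth. We also find that $1/2$ is the critical decay exponent for perturbations of general Cayley graphs.
\end{abstract}

\tableofcontents

\section{Introduction}

A weighted graph is called \emph{Liouville} if all its bounded harmonic functions are constant. We study what happens to this property when the edge weights of a Cayley graph are perturbed. The model result comes from Moser's Harnack inequality \cite{Mos61}: bounded entire solutions of
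\[
\dv(A(x)\nabla u)=0\quad\text{in }\mathbb R^n
\]
are constant for every measurable, uniformly elliptic matrix $A$. The same holds for arbitrary uniformly elliptic conductances on a Cayley graph of polynomial growth, since volume doubling and the Poincar\'e inequality imply the Harnack inequality \cite{Del99}.

For general graphs and manifolds the situation is different. Lyons \cite{Lyo87} showed that the Liouville property is unstable under bounded changes of the weights, and Benjamini \cite{Ben91} found examples of polynomial growth. These examples are highly inhomogeneous. For groups, stability has long been studied; see \cite{KV83,BK10} and the recent paper \cite{Gou26}. Benjamini and Revelle \cite{BR11} proved that Green functions and recurrence of sets can be unstable on Liouville groups. Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY15} asked whether a small perturbation of a Cayley graph can change its harmonic functions drastically.

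Groups of subexponential growth are the natural test case. By Avez's theorem \cite{Ave74}, they are Liouville for every finite generating set and all invariant weights. The entropy argument behind this theorem also applies to stationary random graphs \cite{BC12}. This leaves the following problem: \emph{does Avez's theorem, like Moser's, hold for all uniformly elliptic conductances?} Our first main result shows that it does not, even for perturbations that vanish at infinity. The conditions are defined in Section \ref{s.prelim}, and $|e|$ is the distance of the edge $e$ from a base point.

\begin{theorem}\label{t.main}
Let $\alpha\in[0,1)$, $\gamma\in(0,\frac{1-\alpha}2)$ and $\varepsilon\in(0,1)$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Let $\Gamma$ be a graph of bounded degree that satisfies the isoperimetric inequality \eqref{Iso} and has a uniform height function \eqref{UH}. Then there are conductances $w$ with
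\begin{equation}\label{e.decay}
|w(e)-1|\le\varepsilon(1+|e|)^{-\gamma}\quad\text{for all edges }e,
\end{equation}
such that $(\Gamma,w)$ is not Liouville.
\item The hypotheses of \textup{(1)} hold for the standard Cayley graph of every Grigorchuk group $G_\omega$ with the growth bound \eqref{V}. In particular, for the first Grigorchuk group $G$ one may take $\gamma=1/9$.
\end{enumerate}
\end{theorem}

\begin{remark}
We comment on the scope of Theorem \ref{t.main}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item No edge is added or removed. The perturbed operator is symmetric, and its ellipticity ratio is as close to $1$ as we wish.
\item The question in \cite{BDKY15} is asked with random perturbations in mind. Theorem \ref{t.main} answers its deterministic form within the class of groups of subexponential growth.
\item By Avez's theorem, the conductances in (2) cannot be invariant. Thus the theorem does not address the dependence of the Liouville property on the generating set.
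\end{enumerate}
\end{remark}

The difficulty is that symmetric conductances do not allow one to prescribe a drift. We obtain a drift from isoperimetry. Condition \eqref{Iso} provides a small flow whose divergence is much larger than $1/|x|$, and the conductances are chosen so as to add this flow to the current of a harmonic function $h$. The resulting drift can confine the walk to either of two disjoint regions of the form $\{\pm h>(R+|x|)^\beta\}$.

Our second main result says which perturbations are always harmless.

\begin{theorem}\label{t.stable}
Let $w,w'$ be conductances on a graph $\Gamma$ of bounded degree, and let $N(\delta)$ be the number of edges with $|w(e)-w'(e)|>\delta$. If
\begin{equation}\label{SE}\tag{$\mathrm{SE}$}
\int_0^\infty\delta\,\log(1+N(\delta))\dif\delta<\infty,
\end{equation}
then $(\Gamma,w)$ is Liouville if and only if $(\Gamma,w')$ is Liouville. In particular, this conclusion holds if $|w(e)-w'(e)|\le C(1+|e|)^{-\gamma}$ with $\gamma>1/2$, and under \eqref{V} it holds for $\gamma>\alpha/2$.
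\end{theorem}

The closest earlier result is due to Ancona \cite{Anc97}. For weakly coercive operators on manifolds, he obtained the stronger conclusion that the Green functions are comparable, assuming that the perturbation has an integrable radial majorant. For power decay this means $\gamma>1$. The quadratic form of \eqref{SE} is in the spirit of the perturbation theory of elliptic measure \cite{FKP91}. Theorem \ref{t.stable} needs neither a spectral gap nor a scale-invariant Harnack inequality, and its exponents cannot be improved.

\begin{theorem}\label{t.sharp}
Let $\varepsilon\in(0,\frac12]$. The standard Cayley graphs of $G\times G$ and of $(\bZ\wr\bZ^2)\times(\bZ\wr\bZ^2)$ are Liouville. However, the following hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item On $G\times G$ there are non-Liouville conductances $1\le w\le1+\varepsilon$ such that
\[
\#\{e:w(e)-1>\delta\}\le\exp\big(C\delta^{-2}\log^5(1/\delta)\big)\quad\text{for all }\delta\in(0,\tfrac12).
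\]
\item On $(\bZ\wr\bZ^2)\times(\bZ\wr\bZ^2)$ there are, for each $\gamma\in(0,\frac12)$, non-Liouville conductances satisfying \eqref{e.decay}.
\end{enumerate}
\end{theorem}

The construction behind Theorem \ref{t.sharp} also gives an unweighted example.

\begin{corollary}\label{c.QI}
The first Grigorchuk group is quasi-isometric to a graph of bounded degree that is not Liouville.
\end{corollary}

For the group $G$ itself, our results place the critical decay exponent between $0.116$ and $0.384$. We do not determine its value, and we do not treat the endpoint $\gamma=1/2$ for general graphs.

Section \ref{s.prelim} contains the definitions and the facts about Grigorchuk groups that we quote. Theorem \ref{t.main}(1) is proved in Section \ref{s.instab} and Theorem \ref{t.stable} in Section \ref{s.stab}. Section \ref{s.prod} gives a second instability criterion, for product graphs. In Section \ref{s.ex} we apply the two criteria to groups and obtain the remaining statements. Two standard random walk estimates are proved in Appendix \ref{s.app}.

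\begin{notation}
The following conventions are used throughout.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\Gamma=(V,E)$ is an infinite connected graph with degrees at most $D$ and with a base point $o$. We put $|x|=d(o,x)$, $B(r)=\{x:|x|\le r\}$ and $|xy|=\min(|x|,|y|)$ for $xy\in E$.
\item For $A\subset V$, $\partial A$ is the set of edges with exactly one endpoint in $A$. An edge \emph{touches} $A$ if it has at least one endpoint in $A$.
\item The Cayley graph of a group with generating set $S$ has edges $\{g,gs\}$, $s\in S$, and base point the identity. Products of graphs are Cartesian products.
\item The constant $C$ may change from line to line.
\end{enumerate}
\end{notation}

\section{Preliminaries}\label{s.prelim}

\subsection{Conductances and flows}

By \emph{conductances} we mean a function $w:E\to[\Lambda^{-1},\Lambda]$ for some $\Lambda\ge1$. Put
\[
\nabla f(x,y)=f(y)-f(x),\qquad \Delta_wf(x)=\sum_{y\sim x}w(xy)\nabla f(x,y).
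\]
A function is \emph{$w$-harmonic} if $\Delta_wf=0$, and \emph{$w$-superharmonic} if $\Delta_wf\le0$. The \emph{$w$-walk} is the continuous-time Markov chain with generator $\Delta_w$. We omit $w$ when $w\equiv1$, and $(X_t)$ denotes the walk with $w\equiv1$ started at $o$.

A \emph{flow} is an antisymmetric function $P$ on oriented edges, and $\dv P(x)=\sum_{y\sim x}P(x,y)$. We also write
\[
\sC(f,f')(x)=\sum_{y\sim x}\nabla f(x,y)\nabla f'(x,y).
\]

\subsection{List of conditions}

\begin{definition}
Let $\alpha\in[0,1]$. The \emph{growth bound} \eqref{V} and the \emph{isoperimetric inequality} \eqref{Iso} state that, for some $C$,
\begin{align}
\#B(r)&\le\exp(C(1+r)^\alpha)&&\text{for all }r\ge0,\label{V}\tag{$\mathrm V_\alpha$}\\
\sum_{x\in A}(1+|x|)^{-\alpha}&\le C\,\#\partial A&&\text{for all finite }A\subset V.\label{Iso}\tag{$\mathrm{Iso}_\alpha$}
\end{align}
\end{definition}

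\begin{definition}
We say that $\Gamma$ has a \emph{uniform height function} if there are a harmonic function $h$ with $|\nabla h|\le1$ and constants $\eta,L>0$ such that
\begin{equation}\label{UH}\tag{$\mathrm{UH}$}
\text{the endpoints of each edge are joined by a path of at most $L$ steep edges,}
\end{equation}
where an edge is \emph{steep} if $|\nabla h|\ge\eta$ on it.
\end{definition}

\begin{definition}
A \emph{rate} is a nonincreasing function $\varphi:[0,\infty)\to(0,1]$ such that $\varphi(t)\le C\varphi(2t)$ for all $t$ and $\sqrt t\,\varphi(t)\to\infty$. We say that $\Gamma$ has a \emph{clock} with rate $\varphi$ if there is $\tau:V\to[0,\infty)$ such that $\sqrt\tau$ is Lipschitz and
\begin{equation}\label{Cl}\tag{$\mathrm{Cl}_\varphi$}
\tau(X_t)=t+o(t\varphi(t))\quad\text{almost surely as }t\to\infty.
\end{equation}
\end{definition}

\subsection{Grigorchuk groups}\label{ss.grig}

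Let $\omega=\omega_0\omega_1\cdots$ be a sequence in the letters $b,c,d$ that is not eventually constant. The group $G_\omega$ of \cite{Gri85} acts on the right on infinite binary sequences and is generated by the set $S=\{a,b,c,d\}$ of involutions defined as follows. The letter $a$ changes the first digit. Each $s\in\{b,c,d\}$ fixes $111\cdots$. If $\xi$ begins with $1^n0$, then
\[
\xi s=\xi\ \text{ if }s=\omega_n,\qquad \xi s=\xi^*\ \text{ if }s\ne\omega_n,
\]
where $\xi^*$ is obtained from $\xi$ by changing the digit that follows the first $0$. We call $\omega_n$ the \emph{type} of $\xi$; note that $\xi^*$ has the same type. The elements $1,b,c,d$ form a Klein four-group, and $G_\omega$ acts transitively on the words of each length.

The first Grigorchuk group $G$ corresponds to $\omega=dcbdcb\cdots$. For a finite word $u$, the \emph{section} $g_u\in G$ of $g\in G$ is defined by $(u\xi)g=(ug)(\xi g_u)$. It satisfies $(gs)_u=g_us_{ug}$. The definition gives the following description for every $k\ge1$.
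\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G1} Ignoring loops and multiple edges, the Schreier graph of $G$ on $\{0,1\}^k$ is a path with ends $1^k$ and $1^{k-1}0$. The generators $b,c,d$ fix both ends. Their sections are $b,c,d$ in some order at $1^k$, and $a,a,1$ in some order at $1^{k-1}0$. All other sections of generators at words of length $k$ are trivial.
\end{enumerate}
We quote three further results.
\begin{enumerate}[resume,label=\textup{(G\arabic*)}]
\item\label{G2} (Erschler--Zheng \cite[Example 1.3]{EZ20}) The F\o lner function of $G_\omega$ is at least exponential. Equivalently, $\#A/\log(2\#A)\le C\,\#\partial A$ for all finite nonempty $A\subset G_\omega$.
\item\label{G3} (Bartholdi \cite{Bar98}) The group $G$ satisfies \eqref{V} with $\alpha=0.7675$.
\item\label{G4} (\cite[Chapter VIII]{dlH00}) The groups $G$ and $G\times G$ have isomorphic subgroups of finite index.
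\end{enumerate}

\section{Proof of the instability criterion}\label{s.instab}

In this section we assume \eqref{Iso} and \eqref{UH}, and we normalize $h(o)=0$.

\subsection{Two flows}

The first lemma is the usual duality between isoperimetric inequalities and flows; see \cite{BW92,NS10}.

\begin{lemma}\label{l.flow}
There is a bounded flow $P_0$ with $\dv P_0(x)=(1+|x|)^{-\alpha}$ for all $x\in V$.
\end{lemma}
\begin{proof}
Put $m(x)=(1+|x|)^{-\alpha}$ and fix an orientation of the edges. Applying \eqref{Iso} to the sets $\{|f|>t\}$ and integrating in $t$, we obtain $\sum_Vm|f|\le C\sum_E|\nabla f|$ for every finitely supported $f$. Hence $\nabla f\mapsto-\sum_Vmf$ is a bounded linear functional on a subspace of $\ell^1(E)$. By the Hahn--Banach theorem it is represented by some $P_0\in\ell^\infty(E)$. Since $\sum_EP_0\nabla f=-\sum_Vf\dv P_0$, we have $\dv P_0=m$.
\end{proof}

\begin{lemma}\label{l.route}
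For each flow $Q$ there is a flow $Q^\sharp$, supported on steep edges, such that $\dv Q^\sharp=\dv Q$ and $|Q^\sharp(e)|\le C\max|Q(e')|$. The maximum is over the edges $e'$ within distance $L$ of $e$, and $C$ depends only on $D$ and $L$.
\end{lemma}
\begin{proof}
For each edge $xy$, send the amount $Q(x,y)$ from $x$ to $y$ along the path given by \eqref{UH}, and sum these flows. An edge is used at most $C(D,L)$ times, and only by paths that belong to edges within distance $L$.
\end{proof}

\subsection{A superharmonic barrier}

Since $\gamma<(1-\alpha)/2$, we can choose $\kappa$ and $\beta$ with
\begin{equation}\label{e.exp}
\gamma<\kappa,\qquad \alpha+\kappa<\beta<1-\kappa .
\end{equation}
Put $\nu=1-\beta-\kappa\in(0,1)$. For a large number $R$, let $\rho(x)=R+|x|$ and $\psi=\rho^\beta$, and define
\[
u=\frac{\psi}{h}+h^{-\nu}\ \text{ on }\{h>0\},\qquad U=\{x:h(x)>0,\ u(x)<1\}.
\]
For $x\in U$ we have
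\begin{equation}\label{e.hU}
4\le R^\beta\le\rho(x)^\beta<h(x)\le\rho(x).
\end{equation}
In particular, $u$ is defined at all neighbours of $U$.

\begin{proposition}\label{p.barrier}
If $R$ is large enough, there are conductances $w$ that satisfy \eqref{e.decay}, are equal to $1$ on all edges not touching $U$, and satisfy $\Delta_wu\le0$ on $U$.
\end{proposition}
\begin{proof}
All constants in this proof are independent of $R$. We write $\overline f$ for the average of $f$ over the two endpoints of an edge.

We first factor the gradient of $u$. On an edge $xy$ touching $U$, the product rule $\nabla(ff')=\overline f\,\nabla f'+\overline{f'}\,\nabla f$ gives
\begin{equation}\label{e.factor}
-\nabla u=W\,(\nabla h+Q),
\end{equation}
where
\[
W(xy)=\frac{\overline\psi}{h(x)h(y)}+\nu\int_0^1\big((1-t)h(x)+th(y)\big)^{-\nu-1}\dif t,
\qquad Q=-\frac{\overline{(1/h)}\ \nabla\psi}{W}.
\]
Here $W$ is symmetric and positive. We extend $Q$ to a flow by setting it equal to zero on the other edges. By \eqref{e.hU}, for $x\in U$ and $y\sim x$,
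\begin{equation}\label{e.W}
W(xy)=W_0(x)\big(1+O(h(x)^{-1})\big),\qquad W_0:=\psi h^{-2}+\nu h^{-\nu-1}.
\end{equation}
Since $W(xy)\ge C^{-1}h(x)^{-\nu-1}$ and $h(x)\le\rho(x)$, we also have
\[
|Q(x,y)|\le C\rho(x)^{\beta-1}h(x)^{\nu}\le C\rho(x)^{-\kappa}.
\]

Next we construct the flow that will replace $Q$. Let $P=\overline{\rho^{-\kappa}}\,P_0$, with $P_0$ from Lemma \ref{l.flow}. Then $|P|\le C\rho^{-\kappa}$. As $\alpha<1$, for large $R$ we have
\begin{equation}\label{e.divP}
\dv P\ge\rho^{-\kappa-\alpha}-C\rho^{-\kappa-1}\ge\tfrac12\rho^{-\kappa-\alpha}.
\end{equation}
Put $P'=Q+(P-Q)^\sharp$. By Lemma \ref{l.route}, $\dv P'=\dv P$ and $|P'|\le C\rho^{-\kappa}$, and $P'=Q$ on every edge that is not steep. Define
\[
w=\frac{\nabla h+P'}{\nabla h+Q}\ \text{ on steep edges touching }U,\qquad w=1\ \text{ on all other edges}.
\]
This is a symmetric function, being a quotient of antisymmetric ones. Since $|\nabla h|\ge\eta$ on steep edges, for large $R$ we have
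\[
|w(e)-1|\le C(R+|e|)^{-\kappa}\le CR^{\gamma-\kappa}(1+|e|)^{-\gamma}\le\varepsilon(1+|e|)^{-\gamma}.
\]

By \eqref{e.factor}, the identity $-w\nabla u=W(\nabla h+P')$ holds on every edge touching $U$, steep or not. Therefore \eqref{e.hU}, \eqref{e.W}, \eqref{e.divP} and $\Delta h=0$ give, on $U$,
\[
-\Delta_wu=W_0\big(\Delta h+\dv P'+O(h^{-1})\big)\ge W_0\big(\tfrac12\rho^{-\kappa-\alpha}-C\rho^{-\beta}\big).
\]
By \eqref{e.exp}, the right-hand side is nonnegative for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}\textup{(1)}]
Apply Proposition \ref{p.barrier} to $h$ and to $-h$, and call the resulting sets $U_+$ and $U_-$. By \eqref{e.hU}, no edge touches both sets. We can thus combine the two perturbations into conductances $w$ satisfying \eqref{e.decay}.

Let $u_\pm$ be the corresponding barrier on $U_\pm$, extended by $1$ outside $U_\pm$. Then $u_+$ is $w$-superharmonic on $V$. Indeed, outside $U_+$ it takes its maximal value, while $u_+=\min(u,1)\le u$ at the neighbours of $U_+$. The same holds for $u_-$. Since $U_+$ and $U_-$ are disjoint,
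\[
0\le1-u_-\le u_+\le1.
\]
Let $K$ be the transition operator of the jump chain of the $w$-walk. The functions $K^nu_+$ decrease and are bounded below by $K^n(1-u_-)\ge1-u_-$. Their limit $v$ is therefore $w$-harmonic, and $1-u_-\le v\le u_+$.

It remains to show that $v$ is not constant. Each vertex $x$ lies on a steep edge, and $\Delta h(x)=0$. Hence $x$ has a neighbour $y$ with $h(y)\ge h(x)+\eta/D$. Iterating, we find points $x_n$ with $|x_n|\le n$ and $h(x_n)\ge n\eta/D$. As $\beta<1$, we get $u_+(x_n)\to0$, so $\inf v=0$. The same argument for $-h$ gives $\sup v=1$.
\end{proof}

\section{Proof of the stability theorem}\label{s.stab}

Let $w,w'$ take values in $[\Lambda^{-1},\Lambda]$ and satisfy \eqref{SE}. Put $\delta_e=|w(e)-w'(e)|$. Fix a ball $\Omega=B(r)$ and a point $x\in\Omega$. Let $\mu_x$ and $\mu'_x$ be the exit distributions from $\Omega$ of the $w$-walk and the $w'$-walk started at $x$. Let $g\ge0$ be the Green function of $w$, so that $-\Delta_wg=\one_{\{x\}}$ on $\Omega$ and $g=0$ outside $\Omega$. In this section, the constants $C$ depend only on $D$ and $\Lambda$.

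\subsection{An estimate for the Green function}

For an edge $e=yz$ put $J(e)=|\nabla g(y,z)|^2/(g(y)+g(z))$, where $0/0=0$.

\begin{lemma}\label{l.J}
For every finite set $F$ of edges, $\sum_{e\in F}J(e)\le C\log(1+\#F)$.
\end{lemma}
\begin{proof}
Summing $-\Delta_wg$ over $\{g>s\}$ gives
\begin{equation}\label{e.flux}
\sum_{e\in\partial\{g>s\}}|\nabla g(e)|\le\Lambda\quad\text{for every }s>0.
\end{equation}
In particular, $|\nabla g|\le\Lambda$. Let $n=\#F\ge1$, and let $m_e$ be the larger value of $g$ at the endpoints of $e$. If $m_e\le1/n$, then $J(e)\le1/n$. If $m_e\ge n$, then $J(e)\le\Lambda^2/n$. These two kinds of edges contribute at most $1+\Lambda^2$. For every other edge,
\[
J(e)\le\frac{|\nabla g(e)|^2}{m_e}\le2|\nabla g(e)|\int_{m_e-|\nabla g(e)|/2}^{m_e}\frac{\dif s}s .
\]
For $s$ inside the interval of integration we have $1/(2n)\le s\le n$ and $e\in\partial\{g>s\}$. By \eqref{e.flux}, the remaining edges therefore contribute at most $2\Lambda\log(2n^2)$.
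\end{proof}

\subsection{Logarithmic estimate}

As in \cite{Mos61}, we pass to the logarithm of a positive solution. The resulting quadratic term absorbs the perturbation.

\begin{lemma}\label{l.log}
There is $M<\infty$, independent of $\Omega$ and $x$, such that every function $\phi>0$ that is $w'$-harmonic in $\Omega$ satisfies
\[
\int\log\phi\dif\mu_x\le\log\phi(x)+M.
\]
\end{lemma}
\begin{proof}
Let $f=\log\phi$. For $y\in\Omega$ we have $\sum_{z\sim y}w'(yz)(e^{\nabla f(y,z)}-1)=0$. Thus Green's formula gives
\begin{equation}\label{e.green}
\int f\dif\mu_x-f(x)=\sum_{y\in\Omega}g(y)\Delta_wf(y)
=\sum_{y\in\Omega}\sum_{z\sim y}g(y)\big[w\nabla f-w'(e^{\nabla f}-1)\big](y,z).
\end{equation}
We claim that each edge $e=yz$ contributes at most $C\delta_e^2J(e)$. Write $t=\nabla f(y,z)$ and $\Phi(t)=e^t-1-t$.

If $y,z\in\Omega$, then positivity and harmonicity of $\phi$ give $|t|\le\log(D\Lambda^2)$, so $\Phi(\pm t)\ge t^2/C$. The contribution of $e$ is
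\begin{align*}
&(w-w')(g(y)-g(z))\,t-w'\big[g(y)\Phi(t)+g(z)\Phi(-t)\big]\\
&\qquad\le\delta_e|\nabla g(e)||t|-C^{-1}(g(y)+g(z))t^2\le C\delta_e^2J(e).
\end{align*}
If $y\in\Omega$ and $z\notin\Omega$, then $J(e)=g(y)$. In this case the claim follows from
\[
\sup_{t\in\mathbb R}\big[wt-w'(e^t-1)\big]=w\log\frac w{w'}-w+w'\le\frac{(w-w')^2}{w'}.
\]

By the claim and Lemma \ref{l.J}, the right-hand side of \eqref{e.green} is at most
\[
C\sum_e\delta_e^2J(e)=C\int_0^\infty2\delta\sum_{e:\,\delta_e>\delta}J(e)\dif\delta
\le C\int_0^\infty\delta\log(1+N(\delta))\dif\delta=:M.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.stable}]
Choose $\theta\in(0,1)$ with $\log(1/\theta)=4(M+\log2)$. We claim that, for every ball $\Omega$, every $x\in\Omega$ and every $A\subset V$,
\begin{equation}\label{e.transfer}
\mu'_x(A)\le\theta\ \Longrightarrow\ \mu_x(A)\le\tfrac14.
\end{equation}
Indeed, let $\phi$ be $w'$-harmonic in $\Omega$ and equal to $\theta+\one_A$ outside $\Omega$. Then $\phi(x)\le2\theta$, and Lemma \ref{l.log} gives $(1-\mu_x(A))\log\theta\le\log(2\theta)+M$. This is \eqref{e.transfer}.

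Suppose that $(\Gamma,w')$ is not Liouville, and take a $w'$-harmonic function $v$ with $\inf v=0$ and $\sup v=1$. Choose $x_0,x_1$ with $v(x_0)\le\theta/2$ and $1-v(x_1)\le\theta/2$, and let $A=\{v>1/2\}$. For each ball $\Omega$ containing both points, Markov's inequality gives $\mu'_{x_0}(A)\le\theta$ and $\mu'_{x_1}(V\setminus A)\le\theta$. By \eqref{e.transfer}, the function $x\mapsto\mu_x(A)\in[0,1]$ is at most $1/4$ at $x_0$ and at least $3/4$ at $x_1$. It is $w$-harmonic in $\Omega$. A subsequential pointwise limit as $\Omega\uparrow V$ shows that $(\Gamma,w)$ is not Liouville. The converse follows by symmetry.

Finally, \eqref{V} and $\delta_e\le C(1+|e|)^{-\gamma}$ imply $\log(1+N(\delta))\le C\delta^{-\alpha/\gamma}$, and $N(\delta)=0$ for large $\delta$. So \eqref{SE} holds when $\gamma>\alpha/2$. Every graph of bounded degree satisfies \eqref{V} with $\alpha=1$.
\end{proof}

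\section{An instability criterion for products}\label{s.prod}

A clock allows one to read the elapsed time from the position of the walk. On $\Gamma\times\Gamma$ we speed up the coordinate whose clock is ahead, so that it stays ahead. Laws of large numbers also underlie the examples in \cite{Lyo87,Ben91}.

\begin{proposition}\label{p.prod}
Assume that $\Gamma$ satisfies \eqref{Cl}. Let $(F_t)_{t\ge0}$ be a nondecreasing family of subsets of $V$ such that, almost surely, $X_t\in F_t$ for all large $t$. Then for each $\varepsilon\in(0,\frac12]$ there are non-Liouville conductances $w$ on $\Gamma\times\Gamma$ with the following property: if $w(e)\ne1$, then there is $s\ge0$ such that $w(e)=1+\varepsilon\varphi(s)$ and $e$ touches $F_s\times F_s$.
\end{proposition}
\begin{proof}
Let $\ell$ be the Lipschitz constant of $\sqrt\tau$. Define
\[
U_+=\big\{(x,y):\ \sqrt{\tau(x)}>\sqrt{\tau(y)}+\ell,\ \ x,y\in F_{2\tau(y)}\big\},\qquad
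U_-=\{(y,x):(x,y)\in U_+\}.
\]
Call an edge \emph{horizontal} if it changes the first coordinate, and \emph{vertical} otherwise. Set $w=1+\varepsilon\varphi(2\tau(y))$ on each horizontal edge that touches $U_+$ and has second coordinate $y$. Define $w$ symmetrically on the vertical edges touching $U_-$, and set $w=1$ elsewhere. Then $w$ has the stated form. The sets $U_\pm$ are disjoint and no edge touches both. Hence the jump rates of the $w$-walk at points of $U_+$ agree with those of the chain with generator
\[
\big(1+\varepsilon\varphi(2\tau(y))\big)\Delta_x+\Delta_y .
\]

Started at $(o,o)$, this chain can be realized as $(X_{A_t},Y_t)$, where $Y$ is an independent copy of $X$ and
\[
A_t=t+\varepsilon\int_0^t\varphi(2\tau(Y_r))\dif r\in[t,\tfrac32t].
\]
The following statements hold almost surely for all large $t$. By \eqref{Cl}, $\tau(Y_r)\le2t$ for $r\in[t/2,t]$, so $A_t-t\ge\frac12\varepsilon t\varphi(4t)\ge C^{-1}\varepsilon t\varphi(t)$. Applying \eqref{Cl} to both $X$ and $Y$, we obtain
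\[
\tau(X_{A_t})-\tau(Y_t)=A_t-t+o(t\varphi(t))\ge(2C)^{-1}\varepsilon t\varphi(t).
\]
Both clock readings are at most $2t$, and $\sqrt t\,\varphi(t)\to\infty$. Thus the difference of their square roots exceeds $\ell$. Moreover $2\tau(Y_t)\ge\frac32t\ge A_t$, so both coordinates lie in $F_{2\tau(Y_t)}$. We conclude that the chain eventually stays in $U_+$.

By the Markov property at a large deterministic time, there is $z_+\in U_+$ such that the chain started at $z_+$ never leaves $U_+$ with probability greater than $1/2$. The same is then true of the $w$-walk. By symmetry there is a corresponding point $z_-\in U_-$. The function
\[
v(z)=\bP_z(\text{the $w$-walk is in $U_+$ at all large times})
\]
is bounded and $w$-harmonic, and $v(z_-)<1/2<v(z_+)$.
\end{proof}

Clocks will be obtained from the following second moment criterion.

\begin{lemma}\label{l.clock}
Let $\tau\ge0$ satisfy $\tau(o)=0$ and $\Delta\tau=1$, and let $\sqrt\tau$ be Lipschitz. Suppose that, for some $\theta>0$,
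\[
\int_0^t\bE\,\sC(\tau,\tau)(X_r)\dif r\le Ct^{2\theta}\log^{3/2}t\quad\text{for all }t\ge2.
\]
Then $\tau(X_t)=t+O(t^\theta\log^{3/2}t)$ almost surely.
\end{lemma}
\begin{proof}
The integral is the second moment of the martingale $M_t=\tau(X_t)-t$. By Doob's inequality, $\bP(\sup_{t\le2^k}|M_t|>2^{k\theta}k^{3/2})\le Ck^{-3/2}$. Now apply the Borel--Cantelli lemma.
\end{proof}

\section{Examples}\label{s.ex}

\subsection{Grigorchuk groups}\label{ss.height}

We use the well-known linear structure of the Schreier graphs of $G_\omega$; see \cite{BG00}. Let $\xi$ be a sequence with infinitely many zeros. Its orbit is infinite, and $\xi'\mapsto\xi'a$ and $\xi'\mapsto(\xi')^*$ are involutions of the orbit without fixed points. Hence the orbit is a two-sided infinite path in which $a$-edges and $*$-edges alternate.

Let $y_\xi$ be the strictly monotone integer-valued function on this path with $y_\xi(\xi)=0$ and $y_\xi(\xi a)=2$, which changes by $2$ across $a$-edges and by $1$ across $*$-edges. Let $\sigma_\xi(\xi')=(-1)^n$, where $n$ is the number of digits in which $\xi'$ differs from $\xi$. Each step along the path changes one digit, so $\sigma_\xi$ alternates along the path. Define $h_\xi(g)=y_\xi(\xi g)$ for $g\in G_\omega$. Then
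\begin{equation}\label{e.gradh}
h_\xi(gs)-h_\xi(g)=\sigma_\xi(\xi g)\cdot
\begin{cases}
2&\text{if }s=a,\\
0&\text{if $s$ is the type of $\xi g$},\\
-1&\text{for the other two generators}.
\end{cases}
\end{equation}
In particular,
\begin{equation}\label{e.harm}
\Delta h_\xi=0,\qquad\Delta(h_\xi^2)=\sC(h_\xi,h_\xi)=6.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.main}\textup{(2)}]
Take $h=h_\xi/2$ and $\eta=1/2$. By \eqref{e.gradh}, the edge $\{g,gs\}$ is steep unless $s$ is the type of $\xi g$. In that case write $s=s's''$ with $\{s,s',s''\}=\{b,c,d\}$. Since $\xi gs'$ also has type $s$, both edges of the path $g,\ gs',\ gs's''$ are steep. Hence \eqref{UH} holds with $L=2$.

Let $A=\{x_1,\dots,x_n\}$ with $|x_1|\le\dots\le|x_n|$. Since $i\le\#B(|x_i|)$, condition \eqref{V} gives $\log(2i)\le C(1+|x_i|)^\alpha$. Therefore, by \ref{G2},
\[
\sum_{x\in A}(1+|x|)^{-\alpha}\le C\sum_{i=1}^n\frac1{\log(2i)}\le\frac{Cn}{\log(2n)}\le C\,\#\partial A.
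\]
This is \eqref{Iso}. The last assertion follows from \ref{G3}, because $1/9<(1-0.7675)/2$.
\end{proof}

\subsection{The square of the first Grigorchuk group}

On the first Grigorchuk group $G$, consider the mean square displacement
\[
\tau(g)=\frac16\int h_\xi(g)^2\dif\xi,
\]
where $\dif\xi$ is the uniform Bernoulli measure. By \eqref{e.gradh} and \eqref{e.harm}, $\sqrt\tau$ is Lipschitz and $\Delta\tau=1$. The function $\tau$ is the squared norm of a harmonic cocycle. Erschler and Ozawa \cite{EO18} showed that such norms concentrate along the random walk when the underlying representation is weakly mixing. We need a quantitative estimate, which we derive from cancellation between two orbits.

Fix distinct sequences $\xi,\zeta$, each with infinitely many zeros, and let $j\ge0$ be the length of their longest common prefix. Let $\sZ$ be the orbit of $(\xi,\zeta)$ under the diagonal action of $G$. The longest common prefix of every pair in $\sZ$ has length $j$. For $z=(z_1,z_2)\in\sZ$ put
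\[
y_1(z)=y_\xi(z_1),\qquad y_2(z)=y_\zeta(z_2),\qquad\sigma(z)=\sigma_\xi(z_1)\sigma_\zeta(z_2).
\]
Let $\sZ'$ be the set of pairs in $\sZ$ whose coordinates have different types. By \eqref{e.gradh},
\begin{equation}\label{e.cross}
\sC(h_\xi,h_\zeta)(g)=\chi(\xi g,\zeta g),\qquad\text{where }\chi:=\sigma\cdot(6-\one_{\sZ'}).
\end{equation}
For $f\in\ell^1(\sZ)$ write $\|\nabla f\|_1=\sum_{z\in\sZ}\sum_{s\in S}|f(zs)-f(z)|$. The constants below do not depend on $\xi$ and $\zeta$.

\begin{lemma}\label{l.cancel}
For every $f\in\ell^1(\sZ)$ we have $\big|\sum_{\sZ}f\chi\big|\le C2^j\|\nabla f\|_1$.
\end{lemma}
\begin{proof}
For $z\in\sZ'$, apply to $z$ the generator that is the type of $z_1$. This fixes $z_1$ and replaces $z_2$ by $z_2^*$. We obtain an involution of $\sZ'$ that reverses $\sigma$, and hence $|\sum_{\sZ'}f\sigma|\le\|\nabla f\|_1$.

To estimate $\sum_\sZ f\sigma$, let $\iota z$ be obtained from $z$ by changing digit number $j+3$ of $z_2$. We claim that each $z\in\sZ$ is joined to $\iota z$ by a path in $\sZ$, in such a way that every edge is used at most $C2^j$ times by all these paths together. Granting the claim, $\iota$ is an involution of $\sZ$ that reverses $\sigma$, and so
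\[
\Big|\sum_\sZ f\sigma\Big|\le\frac12\sum_{z\in\sZ}|f(z)-f(\iota z)|\le C2^j\|\nabla f\|_1 .
\]

To prove the claim, suppose first that $j=0$. If $z_2$ begins with $10$, then $z_1$ begins with $0$, and $\iota z=zd$. If $z_2$ begins with $11$, then $\iota z=z(aba)d(aba)$. Indeed, the involution $aba$ preserves first digits, and it changes only the second digit of a sequence beginning with $1$. If $z_2$ begins with $0$, conjugate these words by $a$. Thus $\iota z$ is reached by a word of length at most $9$.

Now let $j\ge1$. Write $z=(u\xi',u\zeta')$ with $u\in\{0,1\}^j$, and call $(\xi',\zeta')$ the \emph{tail} of $z$. Take the word of length at most $9$ found above for the tail. For each of its letters in turn, move the prefix along the path in \ref{G1} to the appropriate end, and apply there a generator whose section is that letter. Finally move the prefix back to $u$. Moving the prefix does not change the tail, so we arrive at $\iota z$.

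This path consists of at most $10$ simple paths and at most $9$ further steps. It therefore uses each edge a bounded number of times. Moreover, all tails along it are obtained from the tail of $z$ by words of length at most $9$. Hence a given edge is used only by points $z$ with one of boundedly many tails, and there are at most $C2^j$ such points.
\end{proof}

\begin{proposition}\label{p.clockG}
Almost surely, $\tau(X_t)=t+O(t^{3/4}\log^{3/2}t)$.
\end{proposition}
\begin{proof}
Since $\nabla(h_\xi^2)=2h_\xi\nabla h_\xi+(\nabla h_\xi)^2$ and $|\nabla h_\xi|\le2$,
\begin{equation}\label{e.Ctau}
\sC(\tau,\tau)\le C+C\iint h_\xi h_\zeta\,\sC(h_\xi,h_\zeta)\dif\xi\dif\zeta .
\end{equation}
For $t\ge2$ put $T(\xi,\zeta)=\int_0^t\bE\,[h_\xi h_\zeta\,\sC(h_\xi,h_\zeta)](X_r)\dif r$. By Lemma \ref{l.mart}, $|T(\xi,\zeta)|\le Ct^2$.

We need a better bound when $j$ is small. Let $p_r$ be the law of the random walk $(\xi X_r,\zeta X_r)$ on $\sZ$, and put
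\[
I(r)=\sum_{z\in\sZ}\sum_{s\in S}\big(\sqrt{p_r(zs)}-\sqrt{p_r(z)}\big)^2 .
\]
By Lemma \ref{l.mart}, the fourth moments of $y_1$ and $y_2$ under $p_r$ are at most $C(1+r)^2$. The product rule and the Cauchy--Schwarz inequality therefore give
\begin{align*}
\|\nabla(p_ry_1y_2)\|_1
&\le C\sum_{\sZ}p_r\,(1+|y_1|+|y_2|)+\sum_{z,s}|p_r(zs)-p_r(z)|\,|y_1(z)y_2(z)|\\
&\le C(1+r)^{1/2}+C(1+r)I(r)^{1/2}.
\end{align*}
The map $(y_1,y_2):\sZ\to\bZ^2$ is injective. Also, an integer-valued random variable $Y$ has entropy at most $C+2\bE\log(1+|Y|)$, by comparison with the law proportional to $(1+|n|)^{-2}$. Thus $p_t$ has entropy at most $C\log t$, and Lemma \ref{l.ent} gives $\int_0^tI(r)\dif r\le C\log t$. By \eqref{e.cross} and Lemma \ref{l.cancel}, applied to $f=p_ry_1y_2$, we obtain
\[
|T(\xi,\zeta)|\le C2^j\int_0^t\|\nabla(p_ry_1y_2)\|_1\dif r\le C2^jt^{3/2}\log^{1/2}t .
\]

The pairs $(\xi,\zeta)$ with a given value of $j$ have measure $2^{-j-1}$. Hence \eqref{e.Ctau} yields
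\[
\int_0^t\bE\,\sC(\tau,\tau)(X_r)\dif r\le Ct+C\sum_{j\ge0}2^{-j}\min\big(t^2,\ 2^jt^{3/2}\log^{1/2}t\big)\le Ct^{3/2}\log^{3/2}t .
\]
Now apply Lemma \ref{l.clock} with $\theta=3/4$.
\end{proof}

\begin{lemma}\label{l.range}
There are nondecreasing finite sets $F_t\subset G$, $t\ge0$, with $\log\#F_t\le C\sqrt t\log t$ for $t\ge2$, such that almost surely $X_t\in F_t$ for all large $t$.
\end{lemma}
\begin{proof}
Let $F^{(k)}$ be the set of elements whose sections at all words of length $k$ lie in $\{1,a,b,c,d\}$. These sets increase with $k$. An element is determined by its sections and by the induced automorphism of the binary tree of depth $k$. Hence $\#F^{(k)}\le5^{2^k}2^{2^k}$. Put $F_t=F^{(k(t))}$, where $k(t)$ is the least $k\ge1$ with $2^k\ge\sqrt t\log(2+t)$.

Let $T$ be large and $k=k(T)$. Suppose that $X_t\notin F^{(k)}$ for some $t\le2T$, and let $u$ be a word of length $k$ at which the section of $X_t$ is not in $\{1,a,b,c,d\}$. Both $\{1,a\}$ and $\{1,b,c,d\}$ are groups. So by \ref{G1}, the trajectory $(uX_r)_{r\le t}$ visits both ends of a path of length $2^k-1$. For $\xi=u000\cdots$, the oscillation of $h_\xi(X_r)$ over $r\le2T$ is then at least $2^k-1$. Consequently,
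\[
\sup_{r\le2T}|h_\xi(X_r)|\ge\tfrac14\sqrt T\log T .
\]
By Lemma \ref{l.mart} with $\lambda=8/\sqrt T$, this event has probability at most $CT^{-2}$ for each $u$. There are at most $CT$ words $u$. Applying the Borel--Cantelli lemma along $T=2^m$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sharp}\textup{(1)}]
The group $G\times G$ has subexponential growth, so it is Liouville by \cite{Ave74}. Let $\varphi$ be a rate that equals $t^{-1/4}\log^2t$ for large $t$. By Proposition \ref{p.clockG}, $G$ satisfies \eqref{Cl}. Apply Proposition \ref{p.prod} with the sets from Lemma \ref{l.range}.

If $w(e)-1>\delta$, then $e$ touches $F_s\times F_s$ for some $s$ with $\varphi(s)>\delta$. This forces $s\le s_\delta:=C\delta^{-4}\log^8(1/\delta)$. Hence there are at most $8(\#F_{s_\delta})^2\le\exp(C\delta^{-2}\log^5(1/\delta))$ such edges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.QI}]
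Apply Proposition \ref{p.prod} to $G$ with $\varphi\equiv1$, $F_t=G$ and $\varepsilon=1/2$. Then $2w$ takes values in $\{2,3\}$. Replace each edge $e$ of $G\times G$ by $2w(e)$ parallel paths of length two. A $w$-harmonic function extends by linear interpolation to a harmonic function on the new graph, which is therefore not Liouville. The new graph is quasi-isometric to $G\times G$, and hence to $G$ by \ref{G4}.
\end{proof}

\subsection{A wreath product}

An element of $\bZ\wr\bZ^2$ is a pair $(f,q)$, where $f:\bZ^2\to\bZ$ has finite support and $q\in\bZ^2$. The six standard generators move $q$ to a neighbour or change $f(q)$ by $\pm1$.

\begin{proof}[Proof of Theorem \ref{t.sharp}\textup{(2)}]
The group $\bZ\wr\bZ^2$ is Liouville, because its lamp group is abelian and its base is recurrent; see \cite{KV83,Gou26}. Its square is Liouville by the entropy criterion of \cite{KV83} and the subadditivity of entropy.

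Let $\tau(f,q)=\frac12\sum_{x\in\bZ^2}f(x)^2$. Then $\sqrt\tau$ is Lipschitz, $\Delta\tau=1$, and $\sC(\tau,\tau)(f,q)=2f(q)^2+\frac12$. Write $X_t=(f_t,q_t)$. Given the trajectory of $q$, the variable $f_t(q_t)$ is centred, and its variance is twice the time spent at $q_t$. Thus
\[
\bE f_t(q_t)^2=2\int_0^t\bP(q_r=0)\dif r\le C\log(2+t).
\]
Lemma \ref{l.clock} with $\theta=1/2$ shows that \eqref{Cl} holds with $\varphi(t)=(1+t)^{-\gamma}$. The walk jumps at rate $6$, so we may take $F_t=B(7t)$. Apply Proposition \ref{p.prod} with $\varepsilon/14$ in place of $\varepsilon$. An edge touching $F_s\times F_s$ has $|e|\le14s$, so $\varphi(s)\le14(1+|e|)^{-\gamma}$. This gives \eqref{e.decay}.
\end{proof}

\appendix
\section{Random walk estimates}\label{s.app}

\begin{lemma}\label{l.mart}
Let $f$ be harmonic on $\Gamma$, with $f(o)=0$ and $|\nabla f|\le2$. There is $C=C(D)$ such that, for all $\lambda\in(0,1]$ and $t,R>0$,
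\[
\bP\Big(\sup_{r\le t}|f(X_r)|\ge R\Big)\le2e^{-\lambda R+C\lambda^2t},\qquad \bE f(X_t)^4\le C(1+t)^2.
\]
\end{lemma}
\begin{proof}
By Taylor's formula and harmonicity, $\Delta e^{\pm\lambda f}\le C\lambda^2e^{\pm\lambda f}$. So $\exp(\pm\lambda f(X_r)-C\lambda^2r)$ are positive supermartingales, and the maximal inequality gives the first estimate. For the second, take $\lambda=(1+t)^{-1/2}$ and integrate against $4R^3\dif R$.
\end{proof}

The next lemma is a continuous-time form of the standard bound on gradients by entropy increments; compare \cite{BDKY15}.

\begin{lemma}\label{l.ent}
Let $p_r$ and $I(r)$ be as in the proof of Proposition \ref{p.clockG}, and let $H(r)=-\sum_\sZ p_r\log p_r$. Then $2\int_0^tI(r)\dif r\le H(t)$.
\end{lemma}
\begin{proof}
If $z$ is at distance $n$ from the starting point, then $e^{-4r}r^n/n!\le p_r(z)\le(4r)^n/n!$, and there are at most $4^n$ such points. These bounds justify termwise differentiation and summation by parts for $r>0$. Using $(x-y)(\log x-\log y)\ge4(\sqrt x-\sqrt y)^2$, we obtain
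\[
H'(r)=\frac12\sum_{z\in\sZ}\sum_{s\in S}\big(p_r(zs)-p_r(z)\big)\big(\log p_r(zs)-\log p_r(z)\big)\ge2I(r).
\]
Integrate over $[r_0,t]$, use $H(r_0)\ge0$, and let $r_0\downarrow0$.
\end{proof}

\end{document}
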